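# The Open Coloring Axiom with an arbitrarily large continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Todorčević's Open Coloring Axiom does not imply $2^{\aleph_0}=\aleph_2$. Over a model of GCH, a cofinality-preserving extension can satisfy the axiom with the continuum equal to any prescribed cardinal of cofinality at least $\omega_2$, regular or singular. The restriction on the cofinality is necessary.

## 1. Introduction

An *open graph* on a space $X$ is an open, symmetric, irreflexive set $E\subseteq X^2$. It is *countably chromatic* if $X$ is a countable union of independent sets. Todorčević's Open Coloring Axiom [12] is the following statement.

> **OCA.** Every open graph on a separable metrizable space is countably chromatic or has an uncountable clique.

### Previous results

Todorčević showed that OCA is consistent with $\mathfrak c=\aleph_2$ and that it implies $\mathfrak b=\aleph_2$. Whether it implies $\mathfrak c=\aleph_2$ is a long-standing problem; see [5, 7, 9]. To my knowledge, the best previous results are these.

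* Moore [7] proved that $\mathfrak c=\aleph_2$ follows from OCA together with the axiom $\mathrm{OCA}_{\mathrm{ARS}}$ of Abraham, Rubin and Shelah [1].
* Moore [8] showed that if a model and a ccc extension of it both satisfy OCA, then they have the same reals or the old reals become bounded.
* Farah (unpublished; see [5]) proved that OCA restricted to spaces of size $\aleph_1$ is consistent with an arbitrarily large continuum.
* Gilton and Neeman [5] proved that $\mathrm{OCA}_{\mathrm{ARS}}$, which also concerns only spaces of size $\aleph_1$, is consistent with $\mathfrak c=\aleph_3$.

### What is new

We settle the problem for the full axiom.

**Theorem A.** *Assume CH, and let $\kappa$ be an infinite cardinal with $\kappa^{\aleph_1}=\kappa$. There is a cofinality-preserving forcing extension satisfying*
$$\mathrm{OCA}\quad+\quad\operatorname{non}(\mathcal M)=\aleph_2\quad+\quad\operatorname{cov}(\mathcal M)=\mathfrak c=\kappa .$$

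Thus, if ZFC is consistent, OCA is consistent with each of $\mathfrak c=\aleph_3$, $\mathfrak c=\aleph_{\omega+1}$ and $\mathfrak c=\aleph_{\omega_2}$. The same holds for every consequence of OCA, such as the statement that all automorphisms of the Calkin algebra are inner [4].

A standard diagonalization, recalled in Section 7, shows that OCA implies $\operatorname{cf}(\mathfrak c)\ge\omega_2$. Hence the theorem is optimal in the following sense.

**Corollary B.** *Assume GCH. There is a cofinality-preserving extension satisfying $\mathrm{OCA}+\mathfrak c=\kappa$ if and only if $\operatorname{cf}(\kappa)\ge\omega_2$.*

### The method

The method has a parallel in Habič's work on the grounded Martin's Axiom [6]. He observed that a finite-support ccc iteration of ground-model posets is nearly a product: an iterand that stays ccc can be factored out and regarded as the last step. This allowed him to obtain a forcing axiom with singular continuum.

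We give each iterand its own ground model, generated by at most $\aleph_1$ earlier coordinates. These grounds satisfy CH, so Todorčević's construction of ccc posets adding cliques is available in them. Every uncountably chromatic open graph of the final model reflects to such a ground.

The difficulty is to keep a poset built in a small ground ccc over all the other coordinates. For this, a countably closed preparatory forcing thins out the posets so that their points are separated by suitable elementary submodels. A putative uncountable antichain is then analyzed by repeatedly reordering the iteration and removing its last factor.

Iterations with restricted memory are due to Shelah [11] and are central to [5]. Separating points by elementary submodels and duplicating them goes back to [1, 2, 12], and thinned clique forcings are used in [9, 10]. The preparatory forcing is modelled on Baumgartner's forcing for large almost disjoint families [3]. The new ingredients are its separation requirement and Lemmas 2, 5 and 6.

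## 2. Notation

The ground model $V$ satisfies CH. Fix $\kappa$ as in Theorem A and a sufficiently large regular $\theta$. Stronger conditions are smaller.

We identify $2^\omega$ with $\mathcal P(\omega)$. Subsets of $\omega$ code closed subsets of $(2^\omega)^n$, sequences of closed sets, and open graphs in the usual way. Coded sets are reinterpreted in extensions. The closure of an independent set in an open graph is independent, and independence of a coded closed set is absolute. In a *product* of graphs, two tuples are adjacent if they are adjacent in every coordinate.

A *memory* on an ordinal $\rho\le\kappa$ assigns to each $\xi<\rho$ a set $b(\xi)\subseteq\xi$ of size at most $\aleph_1$, so that $\eta\in b(\xi)$ implies $b(\eta)\subseteq b(\xi)$. Put $b(A)=\bigcup_{\xi\in A}b(\xi)$. Call $A\subseteq\rho$ *hereditary* if $b(A)\subseteq A$. Ordinals $\le\rho$ are hereditary, as are all sets $b(A)$ and $A\cup b(A)$. Unions and intersections of hereditary sets are hereditary.

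A *frame* is a nonempty finite $F\subseteq\rho$ with $F\cap b(F)=\emptyset$. Along with the memory we fix surjections $e_\xi:\omega_1\to b(\xi)\cup\{\xi\}$. For $\gamma<\omega_1$, write
$$F^\gamma=F\cup\{e_\xi(i):\xi\in F,\ i<\gamma\}.$$

A *slot* is a pair $(\xi,\alpha)\in\rho\times\omega_1$, with *coordinate* $\xi$ and *time* $\alpha$. For a finite set $u$ of slots, $F(u)$ is its set of coordinates.

* $u$ is a *pattern* if $F(u)$ is a frame.
* $u$ is *above* $\delta$ if all its times are $\ge\delta$.
* $\gamma$ *splits* $u$ if $u$ has both a time $<\gamma$ and a time $\ge\gamma$.

## 3. The preparatory forcing

We define posets $\mathbb S_A$ for hereditary $A$. The definition takes as a parameter, for each frame $F$, an $\mathbb S_{b(F)}$-name $\dot C_F$ for a club in $\omega_1$. In this section these names are arbitrary. Since $b(F)\subseteq\max F$, the definition is a recursion on ordinals: for $A\subseteq\mu$, it uses only the forcing relations of posets $\mathbb S_B$ with $B\subseteq\nu$ for some $\nu<\mu$.

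Consider triples $s=(\delta_s,a_s,S_s)$, where $\delta_s<\omega_1$ is the *height*, $a_s\subseteq\rho$ is countable, and $S_s\subseteq a_s\times\delta_s$. Put
$$s{\restriction}A=(\delta_s,\ a_s\cap A,\ S_s\cap(A\times\omega_1)).$$
Such a triple is a *condition* if, for every frame $F\subseteq a_s$,

* $F^{\delta_s}\subseteq a_s$, and
* $s{\restriction}b(F)$ belongs to $\mathbb S_{b(F)}$ and forces $\delta_s\in\dot C_F$.

The set $\mathbb S_A$ consists of the conditions with $a_s\subseteq A$. The restriction of a condition to a hereditary set is a condition.

A *separation family* for a condition $s$ is a set $R$ of pairs $(\delta,F)$, with $\delta\le\delta_s$ and $F\subseteq a_s$ a frame, that has the following property.

> If $(\delta,F)\in R$ and $u\subseteq S_s$ is above $\delta$, with $F(u)=F$ and $|u|\ge2$, then there is $\gamma$ splitting $u$ such that $s{\restriction}b(F)\Vdash\gamma\in\dot C_F$ and $(\gamma,F')\in R$ for every frame $F'\subseteq F^\gamma$.

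A union of separation families is a separation family, so there is a largest one, $R(s)$. For $\delta\le\delta_s$ and frames $F\subseteq a_s$, the following are immediate.

* **(O1)** If no $u\subseteq S_s$ above $\delta$ has $F(u)=F$ and $|u|\geq2$, then $(\delta,F)\in R(s)$. In particular, $(\delta_s,F)\in R(s)$.
* **(O2)** If $(\delta,F)\in R(s)$ and $\delta\le\delta'\le\delta_s$, then $(\delta',F)\in R(s)$.
* **(O3)** For hereditary $A$, $R(s{\restriction}A)=\{(\delta,F)\in R(s):F\subseteq A\}$.

Define $t\le s$ to mean:

* **(i)** $\delta_t\ge\delta_s$, $a_t\supseteq a_s$, and $S_t\cap(a_s\times\delta_s)=S_s$;
* **(ii)** $(\delta_s,F)\in R(t)$ for every frame $F\subseteq a_s$.

For conditions of equal height, (i) implies (ii). In particular, $s\le s{\restriction}A$. By (O3), restriction to a hereditary set preserves $\le$.

**Lemma 1.** *Let $A$ be hereditary.*

*(a) If $t\le s$ in $\mathbb S_A$, then $R(s)\subseteq R(t)$. Consequently $\le$ is transitive.*

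*(b) If $\langle t_n:n<\omega\rangle$ is decreasing in $\mathbb S_A$, its union $t=(\sup_n\delta_{t_n},\bigcup_na_{t_n},\bigcup_nS_{t_n})$ is a condition below every $t_n$.*

*Proof.* Induct on the least ordinal containing $A$ as a subset. We may thus assume the lemma for $\mathbb S_{b(F)}$ whenever $F\subseteq A$ is a frame.

(a) We check that $R(s)\cup R(t)$ is a separation family for $t$. Let $(\delta,F)\in R(s)$, and let $u\subseteq S_t$ be as in the definition.

If all times of $u$ are below $\delta_s$, then $u\subseteq S_s$. The witness for $s$ still works, since $t{\restriction}b(F)\le s{\restriction}b(F)$. If $u$ is above $\delta_s$, use $(\delta_s,F)\in R(t)$. Otherwise $\delta_s$ splits $u$, and it is a witness because $s$ is a condition and (ii) holds.

(b) Let $F\subseteq a_t$ be a frame. By induction, $t{\restriction}b(F)$ is a condition below every $t_n{\restriction}b(F)$. It forces $\delta_{t_n}\in\dot C_F$ for all large $n$, so it forces $\delta_t\in\dot C_F$. Also $F^{\delta_t}=\bigcup_nF^{\delta_{t_n}}\subseteq a_t$. Thus $t$ is a condition.

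By (a), the sets $R(t_n)$ increase. Since patterns are finite, their union is a separation family for $t$. Hence $t\le t_n$ for all $n$. ∎

The next lemma says that a hereditary part of a condition can be extended freely while the other coordinates wait. For $\eta\notin a_t$ and $T\subseteq\delta_t$, write
$$t+(\eta,T)=(\delta_t,\ a_t\cup\{\eta\},\ S_t\cup(\{\eta\}\times T)).$$

**Lemma 2.** *The following hold for all hereditary $B\subseteq A$, and for all hereditary $D$ and $\eta\notin D$ with $b(\eta)\subseteq D$.*

* $\mathrm{AM}(A,B)$: *If $s\in\mathbb S_A$, $t\in\mathbb S_B$ and $t\le s{\restriction}B$, then $s$ and $t$ have a common extension in $\mathbb S_A$.*
* $\mathrm{EX}(D,\eta)$: *Every $t\in\mathbb S_D$ has an extension $t'\in\mathbb S_D$ of greater height such that $t'+(\eta,T)$ is a condition for every $T\subseteq\delta_{t'}$.*

*Proof.* We prove two implications and then combine them in an induction.

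**Claim 1.** *$\mathrm{EX}(D,\eta)$ holds provided that*

* *$\mathrm{EX}(b(\zeta),\zeta)$ holds for every $\zeta\in b(\eta)$, and*
* *$\mathrm{AM}(D,B)$ holds for every hereditary $B\subseteq D$ such that $B\subseteq\mu$ for some $\mu\in D\cup\{\eta\}$.*

Each of the following requirements on $r$ defines a dense open subset of $\mathbb S_D$.

1. *$\delta_r>\beta$, for a given $\beta<\omega_1$.* Use $\mathrm{AM}(D,\emptyset)$ with a sufficiently high condition $(\beta',\emptyset,\emptyset)$.

2. *$\zeta\in a_r$, for a given $\zeta\in b(\eta)$.* Suppose $\zeta\notin a_r$. Apply $\mathrm{EX}(b(\zeta),\zeta)$ to $r{\restriction}b(\zeta)$, obtaining $r'$. Then $r'+(\zeta,\emptyset)$ extends $r{\restriction}(b(\zeta)\cup\{\zeta\})$. Apply $\mathrm{AM}(D,b(\zeta)\cup\{\zeta\})$.

3. *$r{\restriction}b(F)\Vdash\gamma\in\dot C_F$ for some $\gamma\in(\beta,\delta_r)$, for a given $\beta<\omega_1$ and frame $F\subseteq D\cup\{\eta\}$.* Extend $r{\restriction}b(F)$ to decide an element of $\dot C_F$ above $\beta$. Then use $\mathrm{AM}(D,b(F))$ and requirement 1.

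Put $r_0=t$. By countable closure, choose $r_{n+1}\le r_n$ meeting requirement 2 for all $\zeta\in b(\eta)\cap e_\eta[\delta_{r_n}]$, and requirement 3 for $\beta=\delta_{r_n}$ and all frames $F\subseteq a_{r_n}\cup\{\eta\}$. Let $t'$ be the union of this sequence.

For every frame $F\subseteq a_{t'}\cup\{\eta\}$, we have $F^{\delta_{t'}}\subseteq a_{t'}\cup\{\eta\}$ and $t'{\restriction}b(F)\Vdash\delta_{t'}\in\dot C_F$. Since $b(F)\subseteq D$, adding $(\eta,T)$ does not change the restriction to $b(F)$. This proves Claim 1.

**Claim 2.** *$\mathrm{AM}(A,B)$ holds provided that $\mathrm{EX}(B\cup(A\cap\eta),\eta)$ holds for every $\eta\in A\setminus B$.*

Given $s$ and $t$, enumerate $a_s\setminus B$ increasingly as $\langle\eta_i:i<\lambda\rangle$, where $\lambda<\omega_1$. Put $D_i=B\cup(A\cap\eta_i)$ for $i<\lambda$, and $D_\lambda=A$. Then
$$a_s\cap D_i=(a_s\cap B)\cup\{\eta_j:j<i\}.$$
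We construct a decreasing sequence of conditions $t_i\in\mathbb S_{D_i}$ with $t_i\le s{\restriction}D_i$, starting from $t_0=t$.

Given $t_i$, obtain $t'\le t_i$ from $\mathrm{EX}(D_i,\eta_i)$ and put
$$t_{i+1}=t'+(\eta_i,\{\alpha:(\eta_i,\alpha)\in S_s\}).$$
Then $t_{i+1}\le t'\le t_i$. We verify $t_{i+1}\le s{\restriction}D_{i+1}$. Clause (i) is clear. For frames omitting $\eta_i$, clause (ii) follows from $t_{i+1}\le s{\restriction}D_i$. For frames containing $\eta_i$, it follows from (O1), because $t_{i+1}$ has no slot with coordinate $\eta_i$ and time $\ge\delta_s$.

At a limit $i$, take the union. Every finite subset of $a_s\cap D_i$ lies in an earlier $D_j$, so the union extends $s{\restriction}D_i$. Finally, $t_\lambda$ extends both $s$ and $t$. This proves Claim 2.

Now we prove by induction on $\mu$ all instances with $A\subseteq\mu$ or $D\cup\{\eta\}\subseteq\mu$, respectively. Call a set *bounded* if it is a subset of some ordinal less than $\mu$. The first hypothesis of Claim 1 always holds by induction, since $b(\zeta)\cup\{\zeta\}\subseteq\eta<\mu$. We obtain, in this order:

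* $\mathrm{EX}(D,\eta)$ for bounded $D$, by Claim 1 and the induction hypothesis;
* $\mathrm{AM}(A,B)$ for bounded $B$, by Claim 2, since each $B\cup(A\cap\eta)$ is then bounded;
* $\mathrm{EX}(D,\eta)$ for all $D$, by Claim 1;
* $\mathrm{AM}(A,B)$ for all $B$, by Claim 2. ∎

It follows that $\mathbb S_B$ is a complete suborder of $\mathbb S_A$, with $s{\restriction}B$ a reduction of $s$. For a generic $g\subseteq\mathbb S_\rho$, put
$$g_A=g\cap\mathbb S_A,\qquad S=\bigcup_{s\in g}S_s,\qquad R=\bigcup_{s\in g}R(s).$$
Let $S_\xi=\{\alpha:(\xi,\alpha)\in S\}$, and let $C_F\in V[g_{b(F)}]$ be the value of $\dot C_F$. Say that $\delta$ is *good for $F$* if $\delta\in C_F$ and $(\delta,F')\in R$ for every frame $F'\subseteq F^\delta$.

**Lemma 3.** *The poset $\mathbb S_\rho$ is countably closed and $\aleph_2$-cc. In $V[g]$:*

*(a) Each $S_\xi$ is uncountable.*

*(b) For each frame $F$, we have $(\delta,F)\in R$ for all sufficiently large $\delta<\omega_1$.*

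*(c) If $\delta$ is good for $F$, and $u\subseteq S$ is above $\delta$ with $F(u)=F$ and $|u|\ge2$, then some $\gamma$ good for $F$ splits $u$.*

*Proof.* Countable closure is Lemma 1. Given $\aleph_2$ conditions, by CH we may assume that they have the same height $\delta$, that the sets $a_s$ form a $\Delta$-system with root $a$, and that the sets $S_s$ agree on $a\times\delta$. Choose one of them, $t$, and put $B=a_t\cup b(a_t)$. Since $|B|\le\aleph_1$, another of them, $s$, satisfies $a_s\cap B=a$. Then $t\le s{\restriction}B$, so $s$ and $t$ are compatible by Lemma 2.

The arguments for requirements 1 and 2 above show that it is dense to have arbitrarily large height and to have any given $\xi$ in $a_s$. Together with (ii) and (O2), this proves (b).

For (a), suppose $\xi\in a_s$. Apply $\mathrm{EX}(b(\xi),\xi)$ to $s{\restriction}b(\xi)$, obtaining $t'$. Put
$$t=t'+(\xi,\{\alpha:(\xi,\alpha)\in S_s\}\cup\{\delta_s\}).$$
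The only frame inside $b(\xi)\cup\{\xi\}$ containing $\xi$ is $\{\xi\}$, and we have added just one slot at $\xi$. By (O1), $t\le s{\restriction}(b(\xi)\cup\{\xi\})$. A common extension of $s$ and $t$ forces $\delta_s\in S_\xi$. Hence $S_\xi$ is unbounded.

For (c), use Lemma 1(a) to find $s\in g$ with $u\subseteq S_s$ and $(\delta,F)\in R(s)$. Then apply the definition of a separation family. ∎

## 4. The iteration

For each hereditary $A$ we define a poset $\mathbb P_A\in V[g_A]$. Its generic filter is denoted $G_A$, and we write
$$V_A=V[g_A][G_A].$$
The ground of the $\xi$-th iterand is $V_{b(\xi)}$. At stage $\xi$ we choose $\mathbb S_{b(\xi)}*\dot{\mathbb P}_{b(\xi)}$-names for an open graph $E_\xi$ on $2^\omega$ and for a sequence $\langle y_{\xi,\alpha}:\alpha<\omega_1\rangle$ of distinct points of $2^\omega$. In $V[g_{b(\xi)}]$ we regard them as $\mathbb P_{b(\xi)}$-names. These names do not depend on $S_\xi$, which only selects the points to be used.

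Let $\mathbb Q_\xi$ consist of the finite partial functions $q:S_\xi\to\omega$ such that
$$\alpha\ne\beta\ \text{ and }\ q(\alpha)=q(\beta)\quad\Longrightarrow\quad(y_{\xi,\alpha},y_{\xi,\beta})\in E_\xi.\tag{1}$$

For a partial function $p$ on slots, $p{\restriction}B$ denotes its restriction to $B\times\omega_1$. Let $\mathbb P_A$ consist of the finite partial functions $p:S\cap(A\times\omega_1)\to\omega$ such that, for every $\xi\in A$, the restriction $p{\restriction}b(\xi)$ belongs to $\mathbb P_{b(\xi)}$ and forces (1) for $q=p(\xi,\cdot)$. Both posets are ordered by reverse inclusion.

The following resembles Habič's factorization.

**Lemma 4.** *(a) If $B\subseteq A$ are hereditary, $p\in\mathbb P_A$, $q\in\mathbb P_B$ and $q\le p{\restriction}B$, then $p\cup q\in\mathbb P_A$. Hence $\mathbb P_B$ is a complete suborder of $\mathbb P_A$.*

*(b) If $D$ is hereditary, $b(\eta)\subseteq D$ and $\eta\notin D$, then $\mathbb P_{D\cup\{\eta\}}$ embeds densely into $\mathbb P_D*\dot{\mathbb Q}_\eta$.*

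*Proof.* (a) Verify the requirement at $\xi\in A$ by induction on $\xi$. For $\xi\in B$, it is the requirement for $q$. For $\xi\notin B$, the restriction $(p\cup q){\restriction}b(\xi)$ is a condition by induction, and it extends $p{\restriction}b(\xi)$. It therefore forces (1) for $p(\xi,\cdot)$.

(b) Use the map $p\mapsto(p{\restriction}D,p(\eta,\cdot))$. A condition of the two-step iteration can be extended to one of the form $(p,\check q)$. Statement (1) for $q$ concerns only $V_{b(\eta)}$. By (a), it is therefore already forced by $p{\restriction}b(\eta)$. So $(p,\check q)$ is in the range of the map. ∎

In particular, in $V[g]$ the sequence $\langle\mathbb P_\xi:\xi\le\rho\rangle$ is equivalent to the finite-support iteration of the $\dot{\mathbb Q}_\xi$.

### Terms and caught patterns

A *term over $A$* is a countable set $c\in V$ of pairs $(p,n)$, where $p$ is a finite partial function from $A\times\omega_1$ to $\omega$, and $n<\omega$. Its value is
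$$c[G]=\{n:\exists p\in G\ (p,n)\in c\}.$$
This depends only on $G_A$. If $\mathbb P_A$ is ccc, then every subset of $\omega$ in $V_A$ is the value of a term over $A$, since the preparatory forcing adds no countable subsets of $V$.

By CH there are $\aleph_1$ terms over any set of size at most $\aleph_1$. For each frame $F$, fix in $V$ an enumeration $\langle c^F_i:i<\omega_1\rangle$ of the terms over $b(F)$.

For a pattern $u$, let $y(u)$ be the tuple of points $y_{\xi,\alpha}$, for $(\xi,\alpha)\in u$, listed in lexicographic order of the slots. Let $E_u$ be the corresponding product of the graphs $E_\xi$. It depends only on the finite sequence of coordinates, and not on the times. We permute factors without comment.

Say that $u$ is **$\delta$-caught** if $y(u)$ belongs to a closed $E_u$-independent set coded by $c_i^{F(u)}[G]$ for some $i<\delta$.

### Suitable models

Let $A$ be hereditary, and let $F$ be a frame with $b(F)\subseteq A$ and $F\cap A=\emptyset$. Let $W=V[g_{A'}]$ for some hereditary $A'\supseteq A$. A countable $M\prec H(\theta)^W$ in $W$ is *suitable for $(A,F)$* if it has the following as elements:

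* $A$, $F$ and $g_A$;
* the restrictions to $A\cup F$ of $b$, of $\xi\mapsto e_\xi$, and of the assignment of names for $E_\xi$ and $\langle y_{\xi,\alpha}:\alpha<\omega_1\rangle$;
* the assignment $F'\mapsto\langle c_i^{F'}:i<\omega_1\rangle$ for frames $F'\subseteq A\cup F$.

For hereditary $D\subseteq A$ in $M$, we then have $\mathbb P_D\in M$ and $M[G_D]\prec H(\theta)^{W[G_D]}$.

If $\mathbb P_A$ is ccc in $W$, elementarity shows that the subsets of $\omega$ in $M[G_D]$ are exactly the values of the terms over $D$ that belong to $M$. In particular, for a frame $F'\subseteq A\cup F$ in $M$,
$$\mathcal P(\omega)\cap M[G_{b(F')}]=\{c_i^{F'}[G]:i<M\cap\omega_1\}.\tag{2}$$

### The requirements

Call the construction *admissible* if the following are forced for all $\xi$, $\alpha$ and $F$.

* **(R1)** The pattern $\{(\xi,\alpha)\}$ is not $\alpha$-caught.
* **(R2)** In $V[g_{b(F)}]$, every $\delta\in C_F$ equals $M\cap\omega_1$ for some $M$ suitable for $(b(F),F)$ that also contains the family
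$$\langle C_{F'}:F'\subseteq F\cup b(F)\text{ a frame},\ F'\ne F\rangle.$$

Requirement (R2) can always be arranged. At stage $\xi$, first choose $b(\xi)$, $e_\xi$, the new enumerations of terms, and the names for the graph and points. Then choose the names $\dot C_F$ with $\max F=\xi$, following the well-order in which $F'$ precedes $F$ when $\max(F\triangle F')\in F$.

Every $F'$ mentioned in (R2) precedes $F$. Indeed, if $\eta\in F'\setminus F$, then $\eta\in b(\zeta)$ for some $\zeta\in F$. We have $\zeta>\eta$, and $\zeta\notin F'$ because $F'$ is a frame. Moreover $b(F')\subseteq b(F)$. All the parameters therefore already exist in $V[g_{b(F)}]$, and a continuous chain of countable elementary submodels containing them gives $C_F$.

In an admissible construction, goodness is inherited:
$$\delta\text{ is good for }F\ \text{ and }\ F'\subseteq F^\delta\text{ is a frame}\quad\Longrightarrow\quad\delta\text{ is good for }F'.\tag{3}$$
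To see this, take $M$ as in (R2). Then $M\cap(F\cup b(F))=F^\delta$. Hence $F'\in M$ and $(F')^\delta\subseteq F^\delta$. If $F'\ne F$, then $C_{F'}\in M$, so $\delta\in C_{F'}$.

## 5. The countable chain condition

Fix an admissible construction of length $\rho$ and a generic $g\subseteq\mathbb S_\rho$. The first lemma moves an independent set from a large model down to the ground of a pattern, at the cost of enlarging the pattern.

**Lemma 5.** *Let $A,F,W$ be as in the definition of suitability. Suppose that $\mathbb P_A$ is ccc in $W$, that $G_A$ is generic over $W$, and that $M$ is suitable for $(A,F)$. Put $\delta=M\cap\omega_1$.*

*Let $u$ be a pattern with $F(u)\subseteq F$, and suppose that $y(u)$ lies in a closed $E_u$-independent set coded in $M[G_A]$. Then there is a finite $v\subseteq S$ above $\delta$ such that*
$$F(v)\subseteq(M\cap A)\setminus b(F(u))\tag{4}$$
*and $u\cup v$ is a $\delta$-caught pattern.*

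*Proof.* Call $(\mu,v)$ a *candidate* if:

* $\mu\in M$ is an ordinal;
* $v\subseteq S$ is finite, is above $\delta$, satisfies (4), and has all coordinates $\ge\mu$;
* $w=u\cup v$ is a pattern, and $y(w)$ lies in a closed $E_w$-independent set coded in $M[G_{b(F(w))\cup(A\cap\mu)}]$.

By hypothesis, $(\sup\{\eta+1:\eta\in A\},\emptyset)$ is a candidate. Choose a candidate $(\mu,v)$ with $\mu$ least. If $\mu=0$, we are done by (2). Suppose that $\mu>0$.

Put $w=u\cup v$ and $D_\nu=b(F(w))\cup(A\cap\nu)$. For $\nu\in M$ we have $D_\nu\in M$ and $E_w\in M[G_{D_\nu}]$. For every $\nu$ we have $y(w)\in W[G_{D_\nu}]$. Let $K$ be the closed independent set witnessing that $(\mu,v)$ is a candidate.

**Case 1: $\operatorname{cf}(\mu)>\omega$.** The set $K$ is coded by the value of a term in $M$ over $D_\mu$. This term is countable, so it is over $D_\nu$ for some $\nu\in M\cap\mu$. Then $(\nu,v)$ is a candidate, a contradiction.

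**Case 2: $\operatorname{cf}(\mu)=\omega$.** Choose a $\mathbb P_{D_\mu}$-name $\dot K\in M$ for $K$ that is forced to be closed and $E_w$-independent. Some $p\in G_{D_\mu}$ forces $y(w)\in\dot K$. Since $M\cap\mu$ is cofinal in $\mu$, there is $\nu\in M\cap\mu$ with $p\in\mathbb P_{D_\nu}$.

In $W[G_{D_\nu}]$, consider the set of all tuples $x$ such that the quotient $\mathbb P_{D_\mu}/G_{D_\nu}$ outright forces $x\in\dot K$. This set is independent and belongs to $M[G_{D_\nu}]$. It contains $y(w)$, because $p\in G_{D_\nu}$. Its closure shows that $(\nu,v)$ is a candidate, a contradiction.

**Case 3: $\mu=\eta+1$.** Then $\eta\in M$. By minimality, $D_\eta\ne D_\mu$, so $\eta\in A\setminus b(F(w))$. Write $D=D_\eta$. We have $b(\eta)\subseteq A\cap\eta\subseteq D$. By Lemma 4, $W[G_{D_\mu}]$ is a $\mathbb Q_\eta$-extension of $W[G_D]$.

Choose a $\mathbb Q_\eta$-name $\dot K\in M[G_D]$ for $K$ that is forced to be closed and independent. Choose $q$ in the $\mathbb Q_\eta$-generic filter forcing $y(w)\in\dot K$. Write
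$$q=q_0\cup\{(\alpha_1,k_1),\dots,(\alpha_n,k_n)\},$$
where $q_0=q{\restriction}\delta\in M$ and $\delta\le\alpha_1<\dots<\alpha_n$. We allow $n=0$. Choose pairwise disjoint basic clopen sets $U_i\ni y_{\eta,\alpha_i}$ such that
$$U_i\times U_j\subseteq E_\eta\quad\text{whenever }i\ne j\text{ and }k_i=k_j.\tag{5}$$

In $W[G_D]$, let $Z$ be the set of all tuples $(x,y_{\eta,\beta_1},\dots,y_{\eta,\beta_n})$ such that $\beta_i\in S_\eta\setminus\operatorname{dom}q_0$ and $y_{\eta,\beta_i}\in U_i$ for each $i$, and
$$q_{\bar\beta}=q_0\cup\{(\beta_1,k_1),\dots,(\beta_n,k_n)\}$$
is a condition forcing $x\in\dot K$. Put $v'=v\cup\{(\eta,\alpha_i):1\le i\le n\}$. Then $Z\in M[G_D]$ and $y(u\cup v')\in Z$.

The set $u\cup v'$ is a pattern. Indeed, $\eta\notin b(F(w))$, while $b(\eta)\subseteq A\cap\eta$ is disjoint from both $F(u)$ and $F(v)$.

We claim that $Z$ is $E_{u\cup v'}$-independent. Suppose that two of its members, given by $(x,\bar\beta)$ and $(x',\bar\beta')$, are adjacent. Then $\beta_i\ne\beta'_j$ for all $i,j$, by irreflexivity when $i=j$ and by disjointness of the $U_i$ otherwise. Thus $q_{\bar\beta}\cup q_{\bar\beta'}$ is a function. It satisfies (1): the pairs $\beta_i,\beta_i'$ are covered by adjacency, and the remaining new pairs by (5). This condition forces the adjacent tuples $x,x'$ into $\dot K$, which is impossible.

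Finally, $b(F(u\cup v'))\cup(A\cap\eta)=D$. The closure of $Z$ therefore shows that $(\eta,v')$ is a candidate, contradicting minimality. ∎

**Lemma 6.** *Suppose that $\xi<\rho$, that $\mathbb P_\xi$ is ccc in $V[g]$, and that $G\subseteq\mathbb P_\xi$ is generic over $V[g]$. Let $u\subseteq S$ be a pattern with $F(u)\subseteq\xi+1$. If $\delta$ is good for $F(u)$ and $u$ is above $\delta$, then $u$ is not $\delta$-caught.*

*Proof.* We argue for all $\delta$ simultaneously, by induction on the natural (Hessenberg) sum
$$\operatorname{rk}(u)=\bigoplus_{(\eta,\alpha)\in u}\omega^\eta .$$
For $|u|=1$, the conclusion follows from (R1).

Suppose that $|u|\ge2$ and that $u$ is $\delta$-caught, as witnessed by $K$. Put $F=F(u)$, $A=b(F)\subseteq\xi$ and $W=V[g_A]$. Then $\mathbb P_A$ is ccc in $W$, and $G_A$ is generic over $W$.

By Lemma 3(c), some $\gamma$ good for $F$ splits $u$. Necessarily $\gamma>\delta$. Let $u_0$ consist of the slots of $u$ with time $<\gamma$, and let $u_1=u\setminus u_0$. Both are nonempty. Put $\delta_0=\delta$ and $\delta_1=\gamma$, so that $u_i$ is above $\delta_i$.

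By (R2), choose $M_0,M_1\in W$ suitable for $(A,F)$ with $M_i\cap\omega_1=\delta_i$. By (2), $K$ is coded in both $M_0[G_A]$ and $M_1[G_A]$.

*We claim that, for some $i<2$, the tuple $y(u_i)$ lies in a closed $E_{u_i}$-independent set coded in $M_i[G_A]$.*

Work in $W[G_A]$. View $K$ as a subset of $(2^\omega)^{|u_0|}\times(2^\omega)^{|u_1|}$, with sections $K_x$. Since $u_0\in M_1$, we have $y(u_0)\in M_1[G_A]$. If $K_{y(u_0)}$ is $E_{u_1}$-independent, it proves the claim with $i=1$.

Otherwise, there are basic clopen sets $U,U'$, both meeting $K_{y(u_0)}$, with $U\times U'\subseteq E_{u_1}$. The set
$$K'=\{x:K_x\cap U\ne\emptyset\text{ and }K_x\cap U'\ne\emptyset\}$$
contains $y(u_0)$, belongs to $M_0[G_A]$, and is closed by compactness. If $x,x'\in K'$ were adjacent, then any $z\in K_x\cap U$ and $z'\in K_{x'}\cap U'$ would give adjacent points $(x,z),(x',z')$ of $K$. So $K'$ is independent, and the claim holds with $i=0$.

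Fix $i$ as in the claim and apply Lemma 5 to $M_i$ and $u_i$. We obtain a $\delta_i$-caught pattern $u'=u_i\cup v\subseteq S$ above $\delta_i$, with
$$F(v)\subseteq(M_i\cap b(F))\setminus b(F(u_i)).$$
Since $F(u')\subseteq F^{\delta_i}$, statement (3) shows that $\delta_i$ is good for $F(u')$.

Every coordinate of $v$ belongs to $b(F(u_{1-i}))$, so it is smaller than $\zeta=\max F(u_{1-i})$. As $v$ is finite,
$$\operatorname{rk}(v)<\omega^\zeta\le\operatorname{rk}(u_{1-i}).$$
Thus $\operatorname{rk}(u')<\operatorname{rk}(u)$, contradicting the induction hypothesis. ∎

**Theorem 7.** *For every admissible construction of length $\rho$, the poset $\mathbb P_\rho$ is ccc in $V[g]$.*

*Proof.* We show by induction on $\xi\le\rho$ that $\mathbb P_\xi$ is ccc in $V[g]$. Limit stages follow from finite support.

Suppose that $\mathbb P_\xi$ is ccc but that $\mathbb Q_\xi$ has an uncountable antichain in some extension $V[g][G_\xi]$. By the $\Delta$-system lemma, we may assume that its members have the form
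$$q_0\cup\{(\alpha_1,k_1),\dots,(\alpha_n,k_n)\},\qquad\alpha_1<\dots<\alpha_n,$$
where $q_0$, $n\geq1$ and the $k_i$ are fixed, and the sets $\{\alpha_1,\dots,\alpha_n\}$ are pairwise disjoint. We may also assume that $y_{\xi,\alpha_i}\in U_i$ for fixed basic clopen sets $U_i$ satisfying (5) for $E_\xi$.

If two of the tuples $(y_{\xi,\alpha_1},\dots,y_{\xi,\alpha_n})$ were adjacent, the corresponding conditions would be compatible. Hence the closure $K$ of the set of these tuples is independent.

In $V[g]$, choose a countable $M\prec H(\theta)$ containing $\xi$, $g$, the whole construction, and a name for a code of $K$. Put $\delta=M\cap\omega_1$. Then $\delta$ is good for every frame $F\in M$. Indeed, $C_F\in M$, so $\delta\in C_F$. Each frame $F'\subseteq F^\delta$ belongs to $M$, so $(\delta,F')\in R$ by Lemma 3(b) and elementarity.

Choose a member of the antichain with $\alpha_1\ge\delta$, and put $u=\{(\xi,\alpha_i):1\le i\le n\}$. Then $y(u)\in K$. Apply Lemma 5 with $W=V[g]$, $A=\xi$ and $F=\{\xi\}$. It gives a $\delta$-caught pattern contained in $S$, above $\delta$, whose frame is a subset of $M\cap(\xi+1)$. This contradicts Lemma 6. ∎

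## 6. Proof of Theorem A

### The construction

We consider pairs $r=(s,p)$, where $s$ is a triple as in Section 3 with $a_s\subseteq\kappa$, and $p$ is a finite partial function from $\kappa\times\omega_1$ to $\omega$. Such a pair is *supported in $B$* if $a_s\subseteq B$ and $\operatorname{dom}p\subseteq B\times\omega_1$.

A *task* is a triple $(B,c,Z)$ such that:

* $B\subseteq\kappa$ has size at most $\aleph_1$;
* $c$ is a term over $B$;
* $Z$ is a set of pairs $(r,d)$, with $r$ supported in $B$ and $d$ a term over $B$.

This notion does not depend on the construction. By CH, $|Z|\le\aleph_1$, so there are $\kappa^{\aleph_1}=\kappa$ tasks. List them in order type $\kappa$, with each occurring $\kappa$ times.

We build an admissible construction of length $\kappa$. At stage $\xi$, consider the $\xi$-th task $(B,c,Z)$. If $B$ is not a hereditary subset of $\xi$, replace the task by $(\emptyset,\emptyset,\emptyset)$. Put $b(\xi)=B$. By Lemma 3 and Theorem 7, applied to the construction so far, $V_B$ has the same $\omega_1$ as $V$.

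In $V_B$, let $E_\xi$ be the open graph on $2^\omega$ coded by $c[G_B]$, and put
$$X_\xi=\{d[G_B]:((s,p),d)\in Z,\ s\in g_B,\ p\in G_B\}.\tag{6}$$
If $E_\xi$ is countably chromatic on $X_\xi$ in $V_B$, replace them by the complete graph and $2^\omega$, respectively.

In either case, in $V_B$ the set $X_\xi$ is not covered by countably many $E_\xi$-independent sets. Working there, recursively choose $y_{\xi,\alpha}\in X_\xi$ different from all earlier points and outside all closed $E_\xi$-independent sets coded by $c_i^{\{\xi\}}[G_B]$ for $i<\alpha$. Fix names for these objects. This ensures (R1). Then choose the clubs so that (R2) holds, as explained in Section 4.

Force with $\mathbb S_\kappa*\dot{\mathbb P}_\kappa$, obtaining $V[g][G]$. The first factor is countably closed and $\aleph_2$-cc, and the second is ccc. Thus the forcing is $\aleph_2$-cc and preserves cofinalities. Let $\mathbb T$ be its dense subset of pairs $(s,p)$ with $s\Vdash\check p\in\dot{\mathbb P}_\kappa$.

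### OCA holds

It suffices to consider a set $X\subseteq2^\omega$ and an open graph $E$ on $2^\omega$. Indeed, a countable base $\{O_n\}$ of a separable metrizable space gives an injection $x\mapsto\{n:x\in O_n\}$ into $2^\omega$. It carries an open graph to a relatively open graph on the image $X$. That graph is induced by the union of all rectangles $U\times U'$, with $U,U'$ disjoint basic clopen sets, whose trace on $X^2$ consists of edges.

So suppose that, in $V[g][G]$, the graph $E$ is not countably chromatic on $X$. Fix a $\mathbb T$-name $\dot X$ for $X$, forced to be a subset of $2^\omega$, and a term $c$ whose value codes $E$. In $V$, choose for every term $d$ over $\kappa$ two maximal antichains $I_d,J_d\subseteq\mathbb T$ as follows.

* Every condition in $I_d$ decides whether $d[\dot G]\in\dot X$.
* Read $d[\dot G]$ as a code for a sequence of closed sets. Every $r\in J_d$ either forces that these sets cover $\dot X$, or comes with a term $d_r$ whose value it forces to be a point of $\dot X$ outside their union.

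These antichains have size at most $\aleph_1$. By CH, closing off in $\omega_1$ steps gives a hereditary $B\in V$ of size at most $\aleph_1$ with the following properties. The term $c$ is over $B$. For every term $d$ over $B$, all conditions in $I_d\cup J_d$ are supported in $B$, and all the associated terms $d_r$ are over $B$. Put
$$Z=\{(r,d):d\text{ is a term over }B,\ r\in I_d,\ r\Vdash d[\dot G]\in\dot X\}.$$
Every real of $V_B$ is the value of a term over $B$. Hence the set defined from $Z$ by (6) is exactly $X\cap V_B$. In particular, $X\cap V_B\in V_B$.

We claim that, in $V_B$, the graph $E$ is not countably chromatic on $X\cap V_B$. Otherwise some term $d$ over $B$ codes a sequence of closed independent sets covering $X\cap V_B$. These sets remain independent in $V[g][G]$, so they do not cover $X$. The member $r$ of $J_d$ in the generic filter then supplies a point $d_r[G]\in X\cap V_B$ outside their union. This is a contradiction.

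By König's theorem, $\operatorname{cf}(\kappa)>\omega_1$, so $B$ is bounded in $\kappa$. The task $(B,c,Z)$ therefore occurs at a stage $\xi$ with $B\subseteq\xi$. At that stage $E_\xi=E$ and $X_\xi=X\cap V_B$.

The generic function $S_\xi\to\omega$ added by $\mathbb Q_\xi$ is total, since any new index can be given an unused value. As $S_\xi$ is uncountable, the function has an uncountable fibre $H$. By (1), $\{y_{\xi,\alpha}:\alpha\in H\}$ is an uncountable $E$-clique contained in $X$. Thus OCA holds.

### The continuum

There are $\kappa$ terms over $\kappa$, so $\mathfrak c\le\kappa$.

At each of the $\kappa$ stages $\xi$ with the empty task, $b(\xi)=\emptyset$ and $\mathbb Q_\xi$ is the poset of all finite partial functions from $S_\xi$ to $\omega$. Let $z_\xi$ be the real read from the first $\omega$ elements of $S_\xi$. By Lemma 4(b), $z_\xi$ is Cohen over $V[g][G_D]$ for every hereditary $D\in V[g]$ omitting $\xi$.

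By the ccc, any family of fewer than $\kappa$ meager Borel sets has all its codes in $V[g][G_D]$ for some hereditary $D\in V[g]$ of size less than $\kappa$. Any $z_\xi$ with $\xi\notin D$ avoids all these sets. As in [6], this argument does not need $\kappa$ to be regular. It follows that $\operatorname{cov}(\mathcal M)=\mathfrak c=\kappa$.

For a single meager set we can take $|D|\le\aleph_1$. Hence any $\aleph_2$ of the reals $z_\xi$ form a nonmeager set. On the other hand, OCA gives $\aleph_2=\mathfrak b\le\operatorname{non}(\mathcal M)$. Therefore $\operatorname{non}(\mathcal M)=\aleph_2$. This completes the proof of Theorem A. ∎

## 7. Optimality

The following is the classical Sierpiński–Zygmund diagonalization, included for completeness.

**Proposition 8.** *OCA implies $\operatorname{cf}(\mathfrak c)\ge\omega_2$.*

*Proof.* By König's theorem it suffices to exclude $\operatorname{cf}(\mathfrak c)=\omega_1$. In that case, write the set of monotone functions $[0,1]\to[0,1]$ as an increasing union $\bigcup_{\alpha<\omega_1}\mathcal F_\alpha$ with $|\mathcal F_\alpha|<\mathfrak c$. Choose distinct $x_\alpha\in[0,1]$, and choose
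$$z_\alpha\in[0,1]\setminus\{f(x_\alpha):f\in\mathcal F_\alpha\}.$$
On $X=\{(x_\alpha,z_\alpha):\alpha<\omega_1\}$, join $(x,z)$ to $(x',z')$ when $(x-x')(z-z')>0$. This graph is open. Every clique and every independent set lies in the graph of a monotone function $[0,1]\to[0,1]$, and so is countable. Hence OCA fails. ∎

Under GCH, $\operatorname{cf}(\kappa)\ge\omega_2$ implies $\kappa^{\aleph_1}=\kappa$. Corollary B now follows from Theorem A and Proposition 8.

## References

1. U. Abraham, M. Rubin and S. Shelah, *On the consistency of some partition theorems for continuous colorings, and the structure of $\aleph_1$-dense real order types*, Ann. Pure Appl. Logic 29 (1985), 123–206.
2. U. Abraham and S. Shelah, *Martin's axiom does not imply that every two $\aleph_1$-dense sets of reals are isomorphic*, Israel J. Math. 38 (1981), 161–176.
3. J. E. Baumgartner, *Almost-disjoint sets, the dense set problem and the partition calculus*, Ann. Math. Logic 9 (1976), 401–439.
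4. I. Farah, *All automorphisms of the Calkin algebra are inner*, Ann. of Math. 173 (2011), 619–661.
5. T. Gilton and I. Neeman, *Abraham–Rubin–Shelah open colorings and a large continuum*, arXiv:1904.10516.
6. M. E. Habič, *The grounded Martin's axiom*, Math. Log. Q. 63 (2017).
7. J. T. Moore, *Open colorings, the continuum and the second uncountable cardinal*, Proc. Amer. Math. Soc. 130 (2002), 2753–2759.
8. J. T. Moore, *The Open Coloring Axiom in ccc forcing extensions*, AMS meeting abstract 1031-03-43 (2007).
9. J. T. Moore, *Some remarks on the Open Coloring Axiom*, Ann. Pure Appl. Logic 172 (2021).
10. L. Notaro, *Open colorings and Baumgartner's Axiom*, arXiv:2601.01166.
11. S. Shelah, *Covering of the null ideal may have countable cofinality*, Fund. Math. 166 (2000), 109–136.
12. S. Todorčević, *Partition Problems in Topology*, Contemp. Math. 84, Amer. Math. Soc., 1989.
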